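\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{dfn}{Definition}[section]
\newtheorem{thm}[dfn]{Theorem}
\newtheorem{lem}[dfn]{Lemma}
\newtheorem{cor}[dfn]{Corollary}
\newtheorem{claim}{Claim}[dfn]

\renewcommand{\subset}{\subseteq}
\newcommand{\power}{\wp}
\newcommand{\uphar}{\mathbin{\upharpoonright}}
\newcommand{\HOD}{\mathrm{HOD}}
\newcommand{\ZF}{\mathsf{ZF}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\bB}{\mathbb{B}}
\newcommand{\bR}{\mathbb{R}}
\DeclareMathOperator{\Hull}{Hull}
\DeclareMathOperator{\crit}{crit}
\DeclareMathOperator{\lh}{lh}
\DeclareMathOperator{\ran}{ran}
\DeclareMathOperator{\dom}{dom}
\DeclareMathOperator{\val}{val}

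\title{On measurable successor cardinals in extensions of Nairian models}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that, relative to a Woodin limit of Woodin cardinals, it is consistent with $\ZF$ that every infinite successor cardinal is measurable. This extends the theorem of Goldberg and Sargsyan on infinitely many consecutive measurable cardinals, and it gives the consistency of a hypothesis studied by Busche and Schindler.
\end{abstract}

\section{Introduction}

Without the Axiom of Choice, a successor cardinal can be measurable. Jech \cite{Jech} and Takeuti \cite{Takeuti} obtained this for $\omega_1$, and Apter \cite{Apter} for the successor of a singular cardinal. Consecutive measurable cardinals are much harder to obtain. Under $\mathsf{AD}$, both $\omega_1$ and $\omega_2$ are measurable, and there are runs of three measurable cardinals (see \cite{AJL}), but $\omega_3$ is singular. It is natural to ask whether \emph{every} successor cardinal can be measurable. Even a weaker pattern is known to be strong.

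\begin{thm}[Busche \& Schindler, \cite{BS}]\label{BS}
Assume $\ZF$, that every infinite successor cardinal is weakly compact, and that every uncountable limit cardinal is singular. Then $\mathsf{AD}$ holds in the $L(\bR)$ of a generic extension of $\HOD$.
\end{thm}

To our knowledge, the hypothesis of Theorem \ref{BS} has not been shown consistent from any large cardinal assumption. The closest result is the following recent answer to a question of Henle, Mathias and Woodin \cite{HMW}.

\begin{thm}[Goldberg \& Sargsyan, \cite{GS}]\label{GSintro}
Relative to a Woodin limit of Woodin cardinals, it is consistent with $\ZF$ that there are infinitely many consecutive measurable cardinals.
\end{thm}

The model of Theorem \ref{GSintro} is a minimal Nairian model, a Chang-type model of determinacy introduced by Blue, Larson and Sargsyan \cite{NM,NM2}. In it, $\Theta(V_\alpha)$ is measurable for every infinite $\alpha$, where $\Theta(A)$ is the supremum of the ordinals onto which $A$ can be mapped. This covers every successor cardinal outside the intervals $(\Theta(V_\alpha),\Theta(V_{\alpha+1}))$ with $\alpha$ a limit ordinal of countable cofinality. The first such interval is $(\omega_1,\Theta)$, which contains singular successor cardinals, and there is a proper class of further intervals. We remove all of them.

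\begin{thm}\label{Main}
Relative to a Woodin limit of Woodin cardinals, it is consistent with $\ZF$ that every infinite successor cardinal is measurable and every uncountable limit cardinal is singular.
\end{thm}

In particular, the hypothesis of Theorem \ref{BS} is consistent.

Each interval has to be collapsed to the singular cardinal below it without disturbing the measurable cardinals underneath. We use Prikry-type collapses, in the tradition of Gitik \cite{Gitik} and Apter \cite{Apter}. These require fine ultrafilters of increasing completeness on sets that cannot be well-ordered, whereas the filter extension theorem of \cite{GS} concerns filters on ordinals. Our main task is to produce such ultrafilters.

For this we adapt the argument with condensing sets by which Aksornthong, Gappo, Holland and Sargsyan \cite[Section 2.4]{AGHS} show that the club filter on $\Theta\cap\mathrm{Cof}(\omega)$ measures $\HOD$ in a Chang-type model. (Condensing sets are due to Sargsyan; see \cite{LSA}.) Their idea is as follows. A countable hull that contains enough of the range of a direct limit embedding lifts to an iterable structure lying between two iterates. The derived model of that structure then decides statements about the image of the hull in the direct limit. In \cite{AGHS} the statements concern subsets of $\Theta$ in $\HOD$. Using Vop\v{e}nka forcing, we extend the idea to arbitrary sets of countable sets in a Nairian model.

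\section{Analysis of a minimal Nairian model}

\subsection{Definitions and Notations}

We work in a model $V$ of
\[
\ZF+\mathsf{AD}_{\bR}+\text{``$\Theta$ is regular''}+V=L(\power(\bR))+\mathsf{HPC},
\]
where $\mathsf{HPC}$ is Hod Pair Capturing \cite{CPMP}. Thus $\mathsf{AD}^+$ and $\mathsf{DC}$ hold. Let $\cH$ be the least branch hod premouse whose universe is $V_\Theta^{\HOD}$, and let $I_\gamma=\bigcup_{\alpha<\gamma}\alpha^\omega$.

We adopt the setting in which Theorem \ref{GSintro} is proved; it is consistent relative to a Woodin limit of Woodin cardinals \cite{GS,NM,NM2}. So $\xi<\Theta$ is strongly inaccessible in $N^+=\HOD_{I_\xi}$, meaning that no function in $N^+$ maps a set of rank ${<}\xi$ cofinally into $\xi$. The model $N=N^+\cap V_\xi$ is a minimal Nairian model in the sense of \cite[Definition 1.1]{NM2}. This gives us the following.
\begin{itemize}
\item $N=\bigcup_{\gamma<\xi}N\vert\gamma$, where $N\vert\gamma=L_\gamma(\cH,I_\gamma)$. We regard $\cH\vert\gamma$ as a predicate of $N\vert\gamma$.
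\item (Minimality) In $\cH$, $\xi$ is an inaccessible limit of ${<}\xi$-strong cardinals, and no inaccessible cardinal below $\xi$ is a limit of ${<}\xi$-strong cardinals.
\end{itemize}

From now on $V_\alpha$ means $V_\alpha^N$. We write $A\leq^*B$ if $A$ is empty or $N$ contains a surjection from $B$ onto $A$. Let $\theta_\alpha=\Theta(V_\alpha)^N$, and for limit $\alpha>\omega$ let $\lambda_\alpha=\sup_{\beta<\alpha}\theta_\beta$.

We often use two closure properties of $N$. Every countable subset of $V_\alpha$ belongs to $N$ and is countable there. Also, every subset of $V_\alpha$ that is ordinal definable in $V$ from elements of $N$ belongs to $N$.

In $V$, the set $N$ is a surjective image of $\bR$. Let $\mu$ be the club filter on $\power_{\omega_1}(N)$ in $V$, that is, the image of the club filter on $\power_{\omega_1}(\bR)$ under any such surjection. By Solovay \cite{Solovay}, $\mu$ is a countably complete fine ultrafilter, and it is ordinal definable. The words ``almost every'' refer to $\mu$. The ultrafilter is normal: if $H(\sigma)\cap\sigma\neq\emptyset$ for almost every $\sigma$, then some $b$ lies in $H(\sigma)$ for almost every $\sigma$. Moreover, suppose that each finite tuple from $N$ is assigned a nonempty family of countable subsets of $N$. By uniformization, almost every $\sigma$ includes a member of the family assigned to each of its tuples.

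\begin{dfn}
For infinite $\alpha,\beta<\xi$ and $\sigma\in\power_{\omega_1}(N)$, let
\[
K_{\alpha,\beta}(\sigma)=\bigcup\{\ran(f)\mid f\in\sigma\land f\colon V_\beta\to V_{\alpha+1}\}.
\]
\end{dfn}

Note that $K_{\alpha,\beta}(\sigma)$ belongs to $N$, satisfies $K_{\alpha,\beta}(\sigma)\leq^*V_\beta$, and depends only on $\sigma\cap V_{\alpha+4}$ when $\beta\leq\alpha$. The rest of this section proves the following completeness theorem.

\begin{thm}\label{complete}
Let $\omega\leq\beta<\xi$. For $i<m$, let $\alpha_i,\beta_i<\xi$ be infinite with $\beta_i\geq\beta+3$, and write $K(\sigma)=\langle K_{\alpha_i,\beta_i}(\sigma)\mid i<m\rangle$. Suppose that $F\in N$ is a function such that $F(K(\sigma))\subset V_\beta$ for all $\sigma$. Then $F(K(\sigma))$ has the same value for almost every $\sigma$.
\end{thm}

\subsection{Lemmas from \cite{GS}, \cite{NM2} and \cite{CPMP}}

Let $\langle\kappa_\iota\mid\iota<\xi\rangle$ enumerate the ${<}\xi$-strong cardinals of $\cH$ and their limits.

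\begin{thm}[{\cite[Theorem 1.3]{NM2}}]\label{BLS}
The following hold in $N$ for all $\iota<\iota'<\xi$.
\begin{enumerate}
\item $\kappa_0=\Theta$, and $\kappa_{\iota+1}=\Theta(\kappa_\iota^\omega)$ is regular.
\item $\power(\kappa_\iota^\omega)\subset N\vert\kappa_{\iota+1}$.
\item For every $x\in N\vert\kappa_{\iota'+1}$ there are a transitive $\bar M\in N\vert\kappa_{\iota+2}$, closed under $\kappa_\iota^\omega$-sequences, and an elementary $\pi\colon\bar M\to N\vert\kappa_{\iota'+1}$ such that $\pi\uphar\kappa_{\iota+1}=\mathrm{id}$ and $x\in\ran(\pi)$.
\end{enumerate}
\end{thm}

\begin{cor}\label{LS}
Let $\beta=\omega+\iota<\xi$ and $B=\kappa_{\iota+1}^\omega$.
\begin{enumerate}
\item $V_\beta\leq^*B\leq^*V_{\beta+3}$.
\item If $M\in N$ is transitive and $f\colon B\to M$ is in $N$, then there is a $g\colon B\to M$ in $N$ with $\ran(f)\subset\ran(g)\prec M$.
\item For every limit $\alpha\in(\omega,\xi)$, $\lambda_\alpha$ is singular in $\cH$.
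\end{enumerate}
\end{cor}
\begin{proof}
We have $N\vert\kappa_\iota\leq^*\kappa_\iota^\omega$ via a map in $N\vert\kappa_{\iota+1}$. So Theorem \ref{BLS}(2) gives $V_{\omega+\iota}\subset N\vert\kappa_\iota$ by induction. A second induction gives $\kappa_\iota\leq\theta_{\omega+\iota+1}$. Indeed, this inequality and countable choice imply $\kappa_\iota^\omega\leq^*V_{\omega+\iota+2}$, and hence $\kappa_{\iota+1}\leq\theta_{\omega+\iota+2}$. This proves (1). It also shows that $\theta_{\omega+\iota}\leq\kappa_{\iota+1}\leq\theta_{\omega+\iota+2}$. Thus $\lambda_\alpha$ is a limit of ${<}\xi$-strong cardinals, and (3) follows from minimality.

For (2), apply Theorem \ref{BLS}(3) to $x=(M,f)$. Then $B\subset\ran(\pi)\leq^*B$, and $\ran(f)\subset\ran(\pi)\cap M\prec M$.
\end{proof}

\begin{thm}[\cite{GS}]\label{GS}
The following hold in $N$ for all infinite $\alpha$.
\begin{enumerate}
\item $\theta_\alpha$ is measurable.
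\item There is no $\theta_\alpha$-sequence of distinct subsets of $V_\alpha$.
\item If $\alpha>\omega$ is a limit ordinal, then $\theta_\alpha=\lambda_\alpha^+$.
\item If $\alpha$ is not a limit ordinal of countable cofinality, then $\theta_{\alpha+1}=\theta_\alpha^+$.
\end{enumerate}
\end{thm}

These statements are collected in the introduction of \cite{GS}, where (4) is credited to \cite[Theorem 10.23]{NM}.

Next we recall the theory of hod pairs. Iterates are always countable and non-dropping. We write $\cM_\infty(\cQ,\Psi)$ for the direct limit of the iterates of $(\cQ,\Psi)$, and $\pi_{\cQ,\infty}$ for the direct limit map. The direct limit system is countably directed. An elementary map $e\colon\cQ\to\cS$ is a \emph{map of pairs} from $(\cQ,\Psi)$ to $(\cS,\Lambda)$ if $\Psi$ is the $e$-pullback of $\Lambda$.

\begin{thm}[Steel \cite{CPMP,MPSC}; Siskind \& Steel \cite{SS}]\label{pairs}\leavevmode
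\begin{enumerate}
\item The cutpoint Woodin cardinals of $\cH$ are unbounded in $\Theta$. If $\eta$ is one of them, then $\cH\vert\eta=\cM_\infty(\cP,\Sigma)$ for some hod pair $(\cP,\Sigma)$.
\item If $\bar\delta$ is a cutpoint Woodin cardinal of $\cQ$, then $\pi_{\cQ,\infty}\uphar(\cQ\vert\bar\delta)$ is the direct limit map of $(\cQ\vert\bar\delta,\Psi_{\cQ\vert\bar\delta})$.
\item The pullback of a hod pair under an elementary map is a hod pair. Iteration maps are maps of pairs.
\item (Dodd--Jensen) If there are maps of pairs $(\cP,\Sigma)\to(\cQ,\Psi)\to(\cS,\Sigma_{\cS})$, where $\cS$ is an iterate of $\cP$, then all three pairs have a common iterate, and so the same direct limit. If $e\colon\cQ\to\cQ'$ is a map between pairs that have a common iterate, then $\pi_{\cQ,\infty}\leq\pi_{\cQ',\infty}\circ e$ on ordinals.
\item (Full normalization) Every iterate is the last model of a single normal tree, with the same iteration map and the same tail strategy.
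\item (Generic interpretability, \cite[Theorem 11.1.1]{CPMP}) Suppose that $\cQ$ has a Woodin cardinal above $\nu$. In any $\mathrm{Col}(\omega,\nu)$-generic extension of $\cQ$, the restriction of $\Psi_{\cQ\vert\nu}$ to the countable trees of that extension is uniformly definable from the predicates of $\cQ$.
\end{enumerate}
\end{thm}

Fix cutpoint Woodin cardinals $\delta<\eta$ of $\cH$ such that $\xi<\delta$ and there are infinitely many Woodin cardinals between $\delta$ and $\eta$. The next lemma is a standard derived model computation.

\begin{lem}\label{predict}
There is a formula $\chi$ with the following property. Let $(\cQ,\Psi)$ be a hod pair with direct limit $\cH\vert\eta$ and direct limit map $k$. Suppose that $k(\bar\delta)=\delta$ and $k(\bar\gamma)=\gamma<\xi$, where $\gamma$ has uncountable cofinality. Let $g\in V$ be $\cQ$-generic for a poset in $\cQ\vert\bar\delta$, and let $t\in\bar\gamma^\omega\cap\cQ[g]$. Then for every formula $\phi$,
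\[
N\vert\gamma\models\phi[k\circ t]\iff\cQ[g]\models\chi[\phi,t,\bar\gamma,\bar\delta].
\]
\end{lem}
\begin{proof}
Work in a generic extension of $V$ in which $\bR$ is countable. Using the first $\omega$ Woodin cardinals above $\bar\delta$, form an $\bR^V$-genericity iteration $\cQ\to\cQ^*$ by $\Psi$ with critical point above $\bar\delta$. The model $\cQ^*$ is a direct limit of iterates of $\cQ$, so it embeds into $\cH\vert\eta$ and is well-founded. The iteration map lifts to $\cQ[g]\to\cQ^*[g]$ and fixes $t$. Also, $\bR^V$ is the set of reals of a symmetric collapse of $\cQ^*[g]$.

By Theorem \ref{pairs}(6), the symmetric extension uniformly defines the restriction of $\Psi_{\cQ\vert\bar\delta}$ to the countable trees of $V$. By Theorem \ref{pairs}(2), it therefore computes $\cH\vert\delta$ and $k\uphar\bar\delta$. Every element of $\gamma^\omega$ is the image of a sequence from a single iterate, so it is coded by a real. Hence the symmetric extension can construct $N\vert\gamma$ and evaluate $\phi$ at $k\circ t$.

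Let $\chi$ say that the symmetric collapse forces this computation to return ``true.'' The lemma follows from the homogeneity of the collapse and the elementarity of the lifted map.
\end{proof}

\subsection{Main proofs}

Fix cardinals $\kappa<\gamma$, both of the form $\kappa_{\iota+1}$; they will be specified in the proof of Theorem \ref{complete}. Then $\gamma^\omega=I_\gamma$, and every element of $N\vert\gamma$ is definable over $N\vert\gamma$ from an element of $\gamma^\omega$. We identify $(\gamma^\omega)^\omega$ with $\gamma^\omega$ in the usual way.

Let $\bB$ be the following Vop\v{e}nka poset. A condition is a nonempty ordinal definable set $p\subset(\gamma^\omega)^{n_p}$ with $1\leq n_p<\omega$. We put $q\leq p$ if $n_q\geq n_p$ and $t\uphar n_p\in p$ for all $t\in q$. The canonical enumeration of the conditions lies in $N^+$ and has length ${<}\xi$, since $\xi$ is strongly inaccessible there. Through this enumeration we regard $\bB$ as an element of $\cH\vert\xi$. Let $\dot e\in\cH\vert\xi$ be the name such that $\dot e(i)(n)=a$ exactly when the condition $\{t\in(\gamma^\omega)^{i+1}\mid t(i)(n)=a\}$ is in the generic filter.

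Choose $\rho>\gamma$ of the form $\kappa_{\iota+1}$ with $\bB,\dot e\in\cH\vert\rho$, and write $\rho^+$ for its successor in $\cH$. Let $(\cP,\Sigma)$ be a hod pair with direct limit $\cH\vert\eta$, and put
\[
X=\ran(\pi_{\cP,\infty}).
\]
Replacing $\cP$ by an iterate, we may assume that $\kappa,\gamma,\rho,\delta,\bB,\dot e\in X$. Below, $\Hull$ means the Skolem hull in $\cH\vert\eta$. The set $X\cap\cH\vert\rho^+$ plays the role of the condensing set of \cite{AGHS}.

\begin{dfn}
Let $M=V_{\rho^++\omega}$.
\begin{enumerate}
\item A \emph{hull} is a countable $Z\prec M$ that includes $X\cap\cH\vert\rho^+$ and has $\cH\vert\rho^+$, $N\vert\gamma$ and the enumeration of $\bB$ as elements.
\item A \emph{support} of an ordinal $a$ is a countable set $w\subset\rho$ such that, for some iterate $\cR$ of $\cP$,
\[
a\in\ran(\pi_{\cR,\infty})\subset\Hull(X\cup w).
\]
\item A hull $Z$ is \emph{closed} if every $a\in Z\cap\rho$ has a support included in $Z$.
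\end{enumerate}
\end{dfn}

In the next subsection we prove the following, by an argument that is independent of this one.

\begin{thm}\label{supports}
If $\nu\in\{\kappa,\rho\}$, then every $a<\nu$ has a support included in $\nu$.
\end{thm}

In particular, $\sigma\cap M$ is a closed hull for almost every $\sigma$.

Given a hull $Z$, let $Z^+=\Hull(X\cup(Z\cap\rho))$, and let $\tau_Z\colon\cQ_Z\to\cH\vert\eta$ be the uncollapse map of $Z^+$. Choose an iterate $\cS$ of $\cP$ with $Z^+\subset\ran(\pi_{\cS,\infty})$. Let $\Psi_Z$ be the pullback of $\Sigma_{\cS}$ under $\pi_{\cS,\infty}^{-1}\circ\tau_Z$. By Theorem \ref{pairs}(3), $(\cQ_Z,\Psi_Z)$ is a hod pair that does not depend on $\cS$. Let $k_Z$ be its direct limit map, and put $\hat k_Z=k_Z\circ\tau_Z^{-1}$.

\begin{lem}\label{sandwich}
Let $Z$ be a hull.
\begin{enumerate}
\item $Z^+\cap\cH\vert\rho=Z\cap\cH\vert\rho$.
\item The direct limit of $(\cQ_Z,\Psi_Z)$ is $\cH\vert\eta$.
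\item $\hat k_Z$ fixes every ordinal in $X$, and every ordinal that has a support included in $Z$.
\end{enumerate}
\end{lem}
\begin{proof}
An element of $Z^+\cap\cH\vert\rho$ has the form $f(s)$, where $s\in[Z\cap\rho]^{<\omega}$ and $f\in X$ maps $[\rho]^{<\omega}$ into $\cH\vert\rho$. By acceptability, $f\in\cH\vert\rho^+$. So $f\in Z$, and hence $f(s)\in Z$. Conversely, an element of $Z\cap\cH\vert\rho$ is definable from its position in the canonical well-order, which lies in $Z\cap\rho$. This proves (1).

Suppose that $\cR$ is an iterate of $\cP$ with $\ran(\pi_{\cR,\infty})\subset Z^+$; one example is $\cR=\cP$. We may take $\cS$ to be an iterate of $\cR$. Then
\[
\tau_Z^{-1}\circ\pi_{\cR,\infty}\colon\cR\to\cQ_Z\quad\text{and}\quad\pi_{\cS,\infty}^{-1}\circ\tau_Z\colon\cQ_Z\to\cS
\]
are maps of pairs, since their composition is the iteration map. Theorem \ref{pairs}(4) now gives (2). It also gives, for every ordinal $\bar a\in\cR$,
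\[
\pi_{\cR,\infty}(\bar a)\leq\hat k_Z(\pi_{\cR,\infty}(\bar a))\leq\pi_{\cR,\infty}(\bar a).
\]
This proves (3).
\end{proof}

For $y\in Z\cap\gamma^\omega$, let $j_Z(y)=\hat k_Z\circ y$. Call $e\colon\omega\to Z\cap\gamma^\omega$ \emph{$Z$-generic} if every dense subset of the tree $(\gamma^\omega)^{<\omega}$ that lies in $Z$ contains an initial segment of $e$. Such an $e$ is onto, and every finite sequence from $Z\cap\gamma^\omega$ extends to one. Let
\[
G_e=\{p\in\bB\cap Z\mid e\uphar n_p\in p\}.
\]
We say that $p\in\bB$ \emph{forces $\phi$} if $p$ forces $\chi[\phi,\dot e,\gamma,\delta]$ over $\cH\vert\eta$. This notion does not depend on any hull.

\begin{lem}\label{forces}
Let $Z$ be a hull and let $\phi$ be a formula.
\begin{enumerate}
\item If $e$ is $Z$-generic, then $N\vert\gamma\models\phi[j_Z\circ e]$ if and only if some $p\in G_e$ forces $\phi$.
\item A condition $p\in\bB\cap Z$ forces $\phi$ if and only if $N\vert\gamma\models\phi[j_Z\circ e]$ for every $Z$-generic $e$ with $p\in G_e$.
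\end{enumerate}
\end{lem}
\begin{proof}
Let $D\in\cH$ be dense in $\bB$. Then every tuple from $\gamma^\omega$ has an extension that belongs to some member of $D$. Otherwise the counterexamples of some length would form a condition with no extension in $D$. If $D\in Z^+$, then $D\in Z$ by Lemma \ref{sandwich}(1), and so $G_e$ meets $D$.

It follows that $g=\tau_Z^{-1}[G_e]$ is $\cQ_Z$-generic. The value of $\tau_Z^{-1}(\dot e)$ under $g$ is obtained by applying $\tau_Z^{-1}$ to all entries of $e$. Also, $\hat k_Z$ fixes $\gamma$ and $\delta$. Now (1) follows from Lemma \ref{predict} and the elementarity of $\tau_Z$.

The forward direction of (2) follows from (1). Conversely, suppose that $p$ does not force $\phi$. Then some $q\leq p$ in $Z^+$, and hence in $Z$, forces the negation of $\chi[\phi,\dot e,\gamma,\delta]$. Choose $t\in q\cap Z$ and a $Z$-generic $e$ extending $t$. Then $p\in G_e$, and $\phi[j_Z\circ e]$ fails by (1).
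\end{proof}

\begin{lem}\label{elementary}
For every hull $Z$, the map $j_Z$ extends uniquely to an elementary embedding $j_Z\colon Z\cap N\vert\gamma\to N\vert\gamma$. If $Z_0\subset Z$ is a closed hull, then $j_Z$ is the identity on $Z_0\cap N\vert\gamma$.
\end{lem}
\begin{proof}
Let $\psi$ be a formula in $n$ variables. Suppose that $p=\{t\in(\gamma^\omega)^n\mid N\vert\gamma\models\psi[t]\}$ is nonempty. Then $p$ is a condition that belongs to every hull. Let $\phi(e)$ be the formula $\psi(e\uphar n)$.

Take any closed hull $Z_1$. By Lemma \ref{sandwich}(3), $j_{Z_1}$ is the identity on $Z_1\cap\gamma^\omega$. So $p$ forces $\phi$, by Lemma \ref{forces}(2) applied to $Z_1$. The same lemma applied to $Z$ shows that $N\vert\gamma\models\psi[j_Z\circ t]$ for all $t\in p\cap Z$.

Thus $j_Z$ preserves all formulas with parameters in $Z\cap\gamma^\omega$. Every element of $Z\cap N\vert\gamma$ is definable from such a parameter, so $j_Z$ extends uniquely. The last assertion follows from Lemma \ref{sandwich}(3).
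\end{proof}

The next lemma is our form of condensation.

\begin{lem}\label{condense}
Let $Z\subset Z'$ be hulls. Let $D,\cA\in Z\cap N\vert\gamma$ with $\cA\subset\power_{\omega_1}(D)$. Then
\[
j_Z[Z\cap D]\in j_Z(\cA)\iff j_{Z'}[Z'\cap D]\in j_{Z'}(\cA).
\]
\end{lem}
\begin{proof}
Replacing $\cA$ by its complement if necessary, it suffices to prove the forward direction. Choose $\pi\in Z\cap N\vert\gamma$ mapping a subset of $\gamma^\omega$ onto $D$. Choose a formula $\psi$ that defines $(\cA,\pi)$ from some $y\in Z\cap\gamma^\omega$. Let $\phi(e)$ be the statement
\begin{quote}
$\psi$ defines a pair $(\cA',\pi')$ from $e(0)$, and $\pi'[\ran(e)\cap\dom(\pi')]\in\cA'$.
\end{quote}
Its truth depends only on $e(0)$ and $\ran(e)$. If $e$ is $Z$-generic and $e(0)=y$, then $\phi[j_Z\circ e]$ says exactly that $j_Z[Z\cap D]\in j_Z(\cA)$. The same holds for $Z'$.

Suppose that $j_Z[Z\cap D]\in j_Z(\cA)$, and take a $Z$-generic $e$ with $e(0)=y$. By Lemma \ref{forces}(1), some $q\in G_e$ forces $\phi$. Let $p$ be the projection of $q$ to the first coordinate, so that $p\in Z$ and $\langle y\rangle\in p$.

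We claim that $p$ forces $\phi$. Let $e'$ be $Z$-generic with $p\in G_{e'}$. There is a $Z$-generic $e''$ with $e''(0)=e'(0)$ and $q\in G_{e''}$. Then $\phi[j_Z\circ e'']$ holds. Since $e'$ and $e''$ have the same range, $\phi[j_Z\circ e']$ holds too. The claim now follows from Lemma \ref{forces}(2).

Finally, $p\in Z'$. Apply Lemma \ref{forces}(1) to a $Z'$-generic sequence that begins with $y$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{complete}]
The set $c$ of those $b\in V_\beta$ that lie in $F(K(\sigma))$ for almost every $\sigma$ belongs to $N$. Replacing the values of $F$ by their symmetric differences with $c$, we may assume that $c=\emptyset$. Suppose toward a contradiction that $F(K(\sigma))\neq\emptyset$ for almost every $\sigma$. By normality, it suffices to show that $F(K(\sigma))\cap\sigma\neq\emptyset$ for almost every $\sigma$.

By Corollary \ref{LS}, choose $\kappa=\kappa_{\iota+1}$ so that $B=\kappa^\omega$ satisfies $V_\beta\leq^*B\leq^*V_{\beta+3}$. Let $\alpha^*$ be a limit ordinal above $\kappa$ and all $\alpha_i,\beta_i$. Put $D=V_{\alpha^*}$ and
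\[
\cA=\{\sigma\in\power_{\omega_1}(D)\mid F(K(\sigma))\cap\sigma\neq\emptyset\}.
\]
Then $\cA\in N$, and $K(\sigma)=K(\sigma\cap D)$ for all $\sigma$. Choose $\gamma$ so that $V_{\alpha^*+\omega}\in N\vert\gamma$, and then choose $\rho$, $\cP$ and $M$ as above. Let $M'=V_{\rho^++\omega\cdot2}$.

For almost every $\sigma$, the following hold:
\begin{itemize}
\item $Z_1=\sigma\cap M'$ is elementary in $M'$ and contains $M,B,D,\cA,\beta$ and all $\alpha_i,\beta_i$;
\item $Z=\sigma\cap M$ is a closed hull;
\item $F(K(Z))\neq\emptyset$.
\end{itemize}
Fix such a $\sigma$ and some $b\in F(K(Z))$. We show that $Z\cap D\in\cA$. Let
\[
H=\{f(t)\mid f\in Z_1\land f\colon B\to M\land t\in B\}.
\]
By Corollary \ref{LS}(2) and the elementarity of $Z_1$, the set $H$ is a directed union of elementary submodels of $M$. So $H\prec M$. Clearly $Z\cup\kappa\cup V_\beta\subset H$.

By Theorem \ref{supports} and $\mathsf{DC}$, there is a countable $Z'\prec H$ with $Z\cup\{b\}\subset Z'$ such that every $a\in Z'\cap\kappa$ has a support included in $Z'$. Here it is essential that these supports can be found inside $\kappa$, and hence inside $H$. Note that $Z'$ is a hull.

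\begin{claim}
$j_{Z'}$ is the identity on $Z'\cap D$, and $K(Z')=K(Z)$.
\end{claim}
\begin{proof}
Let $x\in Z'\cap D$. As $x\in H$, there is an $f\colon B\to D$ in $Z_1$ with $x\in\ran(f)$. Then $f\in Z\cap N\vert\gamma$. By the elementarity of $Z'$, we have $x=f(t)$ for some $t\in Z'\cap B$. Now $j_{Z'}(f)=f$ by Lemma \ref{elementary}, and $j_{Z'}(t)=t$ by Lemma \ref{sandwich}(3). Hence $j_{Z'}(x)=x$.

Suppose in addition that $x$ is a function from $V_{\beta_i}$ to $V_{\alpha_i+1}$. Since $\beta_i\geq\beta+3$, $Z$ contains a surjection $z\mapsto(t_z,z')$ from $V_{\beta_i}$ onto $B\times V_{\beta_i}$. Put $h(z)=f(t_z)(z')$ if this is defined and lies in $V_{\alpha_i+1}$, and $h(z)=\emptyset$ otherwise. Then $h\in Z$ and $\ran(x)\subset\ran(h)\subset K_{\alpha_i,\beta_i}(Z)$. Therefore $K(Z')=K(Z)$.
\end{proof}

By the claim, $b\in F(K(Z'))\cap Z'$, so $Z'\cap D\in\cA$. The claim and Lemma \ref{elementary} then give $j_{Z'}[Z'\cap D]\in j_{Z'}(\cA)$. Since $j_Z$ is the identity, Lemma \ref{condense} yields $Z\cap D\in\cA$.
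\end{proof}

\subsection{Existence of supports}

It remains to prove Theorem \ref{supports}. For an extender $E$ on the sequence of a premouse, let $\lambda(E)$ be the image of $\crit(E)$ under the ultrapower map. If a tree uses an extender of plus type, then $\lambda$ refers to the underlying extender on the sequence.

We use a standard consequence of the initial segment condition. Suppose that $\crit(E)<\zeta<\lambda(E)$ and that $\zeta$ is inaccessible in the premouse cut at $\lh(E)$. Then $\crit(E)$ is ${<}\zeta$-strong there.

\begin{proof}[Proof of Theorem \ref{supports}]
First we note that $\cH$ satisfies the following.
\begin{quote}
$(\dagger)_\nu$\quad If $\epsilon=\nu$, or if $\epsilon<\nu$ is ${<}\nu$-strong, then the ${<}\epsilon$-strong cardinals are bounded below $\epsilon$.
\end{quote}
Indeed, $\nu$ is ${<}\xi$-strong, and hence so is $\epsilon$. So every ${<}\epsilon$-strong cardinal is ${<}\xi$-strong, and minimality applies.

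Let $a<\nu$, and let $\cS$ be an iterate of $\cP$ with $a\in\ran(\pi_{\cS,\infty})$. Let $\cT$ be the normal tree from $\cP$ to $\cS$, with models $\cM_\zeta$, extenders $E_\zeta$ and main branch $b$. For $\zeta\in b$, let $\nu_\zeta$ be the image of $\pi_{\cP,\infty}^{-1}(\nu)$ in $\cM_\zeta$. Let $\iota$ be the least element of $b$ such that either $\iota$ is the last node, or the extender applied to $\cM_\iota$ along $b$ has critical point greater than $\nu_\iota$. Put $\cR=\cM_\iota$ and $\bar\nu=\nu_\iota$.

Each extender used along $b$ before $\iota$ has critical point at most the current image of $\nu$. So its generators lie below the next image of $\nu$. By induction along $b$, $\cR$ is generated by $\ran(\pi_{\cP,\cR})\cup\bar\nu$, and $\lambda(E_\zeta)\leq\bar\nu$ for all $\zeta<\iota$. Therefore $w=\pi_{\cR,\infty}[\bar\nu]$ is a countable subset of $\nu$ with
\[
\ran(\pi_{\cR,\infty})=\Hull(X\cup w).
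\]
It remains to show that $a\in\ran(\pi_{\cR,\infty})$. This is clear if $\iota$ is the last node, so suppose it is not.

\begin{claim}
$\crit(E_\zeta)>\bar\nu$ for all $\zeta\geq\iota$.
\end{claim}
\begin{proof}
The extender applied to $\cR$ along $b$ has critical point above $\bar\nu$. So $\bar\nu<\lambda(E_\iota)$, and all later models agree with $\cR$ past $\bar\nu$.

Suppose that $\zeta\geq\iota$ and $\epsilon=\crit(E_\zeta)\leq\bar\nu$. Then either $\epsilon=\bar\nu$, or $\epsilon$ is ${<}\bar\nu$-strong in $\cR$. Since $\cR$ satisfies $(\dagger)_{\bar\nu}$, the ${<}\epsilon$-strong cardinals are bounded below $\epsilon$. By the elementarity of the ultrapower by $E_\zeta$, every ${<}\lambda(E_\zeta)$-strong cardinal of $\cM_\zeta\vert\lambda(E_\zeta)$ is less than $\epsilon$.

The least element of $b$ above $\zeta$ is a successor $\zeta'+1$, because $b$ is closed. Its $\cT$-predecessor lies in $[\iota,\zeta]$. Critical points increase along $b$, so
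\[
\bar\nu<\crit(E_{\zeta'})<\lambda(E_\zeta).
\]
In particular $\zeta'\neq\zeta$, so $\zeta'>\zeta$. Then $\lambda(E_\zeta)$ is inaccessible in $\cM_{\zeta'}$ and is less than $\lambda(E_{\zeta'})$. Hence $\crit(E_{\zeta'})$ is ${<}\lambda(E_\zeta)$-strong in $\cM_{\zeta'}\vert\lambda(E_\zeta)=\cM_\zeta\vert\lambda(E_\zeta)$. This gives $\crit(E_{\zeta'})<\epsilon\leq\bar\nu$, a contradiction.
\end{proof}

By the claim, the part of $\cT$ after $\iota$ is a normal tree on $\cR$ above $\bar\nu$. It is by $\Sigma_{\cR}$, since $\Sigma$ normalizes well. So $\cS$ is an iterate of $\cR$, and $\pi_{\cR,\cS}$ is the identity on $\bar\nu+1$. The preimage of $a$ in $\cS$ is less than $\bar\nu$, and therefore $a\in\ran(\pi_{\cR,\infty})$.
\end{proof}

\section{Forcing argument}

The collapse at a limit ordinal $\alpha$ of countable cofinality depends on a cofinal sequence in $\alpha$. We cannot choose such sequences for all $\alpha$ at once. Instead, we add a single Prikry sequence for $\mu$ over $V$, and we derive from it a collapse for every $\alpha$ and every cofinal sequence.

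A \emph{stem} is a finite sequence from $\power_{\omega_1}(N)$. Let $\mathbb{P}\in V$ be the tree Prikry forcing for $\mu$. Its conditions are pairs $(s,T)$, where $T$ is a tree of stems with trunk $s$, and $\{\sigma\mid t^\frown\langle\sigma\rangle\in T\}\in\mu$ for every $t\in T$ extending $s$. The order is inclusion of trees. Let $G=\langle\sigma_n\mid n<\omega\rangle$ be a $V$-generic sequence.

For a sentence $\psi$ of the forcing language, let $S_\psi$ be the set of stems $s$ such that some $(s,T)$ forces $\psi$. Conditions with the same stem are compatible, so $S_\psi\cap S_{\neg\psi}=\emptyset$. We need only two properties of $G$, and neither requires choice.
\begin{enumerate}
\item[(G1)] $\psi$ holds in $V[G]$ if and only if $G\uphar n\in S_\psi$ for all large $n$.
\item[(G2)] If $s\mapsto A_s$ is a function in $V$ from stems to $\mu$, then $\sigma_n\in A_{G\uphar n}$ for all large $n$.
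\end{enumerate}

Let $J$ be the set of pairs $(\alpha,\ell)$ such that $\alpha\in(\omega,\xi)$ is a limit ordinal and $\ell\colon\omega\to\alpha\setminus\omega$ is increasing and cofinal. For $(\alpha,\ell)\in J$, put
\[
g_{\alpha,\ell}=\langle K_{\alpha,\ell(n)}(\sigma_n)\mid n<\omega\rangle.
\]
Let $E(\alpha,\ell)$ be the set of $\omega$-sequences from $V_{\alpha+2}$ that agree with $g_{\alpha,\ell}$ at all but finitely many places. The function $E$ does not change when finitely many $\sigma_n$ are changed.

Let $W^+$ be the class of sets that are hereditarily definable in $(V[G],V)$ from ordinals, $E$, and finitely many elements of $I_\xi\cup\bigcup\ran(E)$. Then $W^+$ is a model of $\ZF$ that includes $N^+$. Each of its elements is definable from ordinals, $E$, an element of $N$, and finitely many sequences $g_{\alpha,\ell}$. Let $W$ be the set of elements of $W^+$ of rank less than $\xi$. Theorem \ref{Main} follows from the next theorem.

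\begin{thm}\label{final}
$W$ is a model of $\ZF$. If $h\subset\mathrm{Col}(\omega,\bR^N)$ is $W$-generic, then in $W[h]$ every infinite successor cardinal is measurable and every uncountable limit cardinal is singular.
\end{thm}

The following lemma says that the collapses above $\zeta$ contribute nothing to subsets of $V_\zeta$. It is the only place where we use Theorem \ref{complete}.

\begin{lem}\label{reduce}
Let $\omega\leq\zeta<\xi$. Let $\langle d_n\mid n<\omega\rangle$ be a sequence of maps $d_n\colon\power_{\omega_1}(N)\to V_\zeta$ that is ordinal definable in $V$ from an element of $N$. Put $u=\langle d_n(\sigma_n)\mid n<\omega\rangle$. Suppose that $Y\subset V_\zeta$ is definable in $(V[G],V)$ from ordinals, $E$, $u$, an element of $N$, and sequences $g_{\alpha_i,\ell_i}$ for $i<m$, where each $\alpha_i>\zeta$. Then there is an $S\in N$ such that
\[
y\in Y\iff(u\uphar n,y)\in S\text{ for all large }n.
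\]
\end{lem}
\begin{proof}
Let $\psi(y)$ be the statement of the forcing language that defines $Y$. Write $K^n(\sigma)=\langle K_{\alpha_i,\ell_i(n)}(\sigma)\mid i<m\rangle$. For a stem $s$, put
\[
d(s)=\langle d_n(s(n))\mid n<\lh(s)\rangle,\qquad K(s)=\langle K^n(s(n))\mid n<\lh(s)\rangle.
\]
Suppose that $d(s)=d(s')$ and $K(s)=K(s')$. Replacing $s$ by $s'$ is an isomorphism between the conditions below these stems, and it preserves the values of all parameters of $\psi$. Hence
\begin{equation}\label{inv}
s\in S_{\psi(y)}\iff s'\in S_{\psi(y)}.
\end{equation}
For $v$ of the form $K(s)$, let
\[
\Phi^0_v=\{(d(s),y)\mid K(s)=v\land y\in V_\zeta\land s\in S_{\psi(y)}\}.
\]
Write $v_n=K(G\uphar n)$. By (G1) and \eqref{inv}, $y\in Y$ if and only if $(u\uphar n,y)\in\Phi^0_{v_n}$ for all large $n$.

There is a $k<\omega$ such that $\Phi^0_v\subset V_{\zeta+k}$ for all $v$. Each $\alpha_i$ is a limit ordinal above $\zeta$, so there is an $n_0$ with $\ell_i(n_0)\geq\zeta+k+3$ for all $i<m$. For $v$ of length $n\geq n_0$, define recursively
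\[
\Phi^{r+1}_v=\text{the value of }\Phi^r_{v^\frown\langle K^n(\sigma)\rangle}\text{ for almost every }\sigma.
\]
At each step the map $v\mapsto\Phi^r_v$ is ordinal definable from an element of $N$, so it belongs to $N$. Thus the value exists by Theorem \ref{complete}. Note that $\Phi^r_v$ consists of pairs whose first entry has length $\lh(v)+r$.

By the countable completeness of $\mu$ and (G2), there is an $n_1\geq n_0$ such that $\Phi^r_{v_{n+1}}=\Phi^{r+1}_{v_n}$ for all $n\geq n_1$ and all $r$. It follows that $\Phi^0_{v_n}=\Phi^{n-n_1}_{v_{n_1}}$ for all $n\geq n_1$. So $S=\bigcup_{r<\omega}\Phi^r_{v_{n_1}}$ is as required.
\end{proof}

\begin{lem}\label{ZF}
$\xi$ is strongly inaccessible in $W^+$. Hence $W\models\ZF$.
\end{lem}
\begin{proof}
For limit $\zeta<\xi$, let $u^\zeta=\langle\sigma_n\cap V_{\zeta+4}\mid n<\omega\rangle$. If $\alpha\leq\zeta$, then $g_{\alpha,\ell}$ is definable from $u^\zeta$, $\alpha$ and $\ell$.

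A \emph{code of level $\zeta$} is a pair $(\zeta,S)\in N$ with $S\subset(V_{\zeta+5})^{<\omega}\times V_\zeta$. Codes of level $\zeta$ lie in $V_{\zeta+\omega}$, and codes in $V_\zeta$ have level less than $\zeta$. Define recursively
\[
\val(\zeta,S)=\{\val(c)\mid c\in V_\zeta\text{ is a code and }(u^\zeta\uphar n,c)\in S\text{ for all large }n\}.
\]
The restriction of $\val$ to $V_\zeta$ is definable from $u^\zeta$.

\begin{claim}
If $x\in W^+$ has rank less than $\beta<\xi$, then $x=\val(c)$ for some code $c\in V_{\omega\cdot(1+\beta)}$.
\end{claim}
\begin{proof}
We use induction on $\beta$; only the successor step needs an argument. Let $x$ have rank at most $\beta$, and let $\zeta=\omega\cdot(1+\beta)$. Let $Y$ be the set of codes $c\in V_\zeta$ with $\val(c)\in x$. By the induction hypothesis, $x=\val[Y]$.

The set $Y$ is definable from ordinals, $E$, $u^\zeta$, an element of $N$, and finitely many $g_{\alpha,\ell}$ with $\alpha>\zeta$. Lemma \ref{reduce}, applied at $\zeta+5$, gives a set $S$ that represents $Y$. We may assume that $(\zeta,S)$ is a code, and then $x=\val(\zeta,S)$.
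\end{proof}

Now let $f\in W^+$ map a set of rank less than $\xi$ into $\xi$. By the claim, $\dom(f)\subset\val[V_\zeta]$ for some limit $\zeta<\xi$. Fix a definition of $f\circ\val\uphar V_\zeta$ from ordinals, $E$, $u^\zeta$, an element of $N$, and finitely many $g_{\alpha,\ell}$.

For each $c\in V_\zeta$ and each stem $s$, there is at most one $a<\xi$ such that a condition with stem $s$ forces that this definition gives the value $a$ at $c$. As in \eqref{inv}, $a$ depends only on $c$ and the pair $(d(s),K(s))$. These pairs range over a set in $N$. So the possible values $a$ form the range of a function in $N^+$ whose domain lies in $N$, and they are bounded below $\xi$. By (G1), they include $\ran(f)$.
\end{proof}

\begin{lem}\label{measure}
Suppose that $\beta\in(\omega,\xi)$ is not a limit ordinal of countable cofinality in $N$. Then $\theta_\beta$ is measurable in $W[h]$.
\end{lem}
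\begin{proof}
By Theorem \ref{GS}(1), fix a $\theta_\beta$-complete nonprincipal ultrafilter $U$ on $\theta_\beta$ in $N$.

\begin{claim}
Every function $f\in W$ from $\theta_\beta$ to subsets of $V_\beta$ is constant on a set in $U$.
\end{claim}
\begin{proof}
Fix a definition of $f$. It uses finitely many $g_{\alpha,\ell}$, and by hypothesis each has $\alpha<\beta$ or $\alpha\geq\beta+\omega$. Let $d_n(\sigma)$ be the tuple of the sets $K_{\alpha,\ell(n)}(\sigma)$ for those with $\alpha<\beta$. Let $u$ and $d(s)$ be as in Lemma \ref{reduce} and its proof.

Each nonempty $K_{\alpha,\ell(n)}(\sigma)$ is the range of a function in $N$ from $V_{\ell(n)}$ to $V_{\alpha+1}$. Such a function is coded by an element of $V_{\alpha+1}\subset V_\beta$. So the set $L$ of all sequences $d(s)$ satisfies $L\leq^*V_\beta$.

Since $\theta_\beta\times V_\beta\leq^*V_{\beta+1}$, we can apply Lemma \ref{reduce} with $\zeta=\beta+k$ for a suitable finite $k$. We obtain an $S\in N$ such that
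\[
y\in f(a)\iff(u\uphar n,a,y)\in S\text{ for all large }n.
\]
Consider the function $a\mapsto\{(t,y)\in L\times V_\beta\mid(t,a,y)\in S\}$. It lies in $N$, and $L\times V_\beta\leq^*V_\beta$. By Theorem \ref{GS}(2), it takes fewer than $\theta_\beta$ values. So it is constant on a set in $U$, and $f$ is constant on the same set.
\end{proof}

Let $\dot f\in W$ be a $\mathrm{Col}(\omega,\bR^N)$-name for a function from $\theta_\beta$ to some $\nu<\theta_\beta$. We have $\mathrm{Col}(\omega,\bR^N)\times\nu\leq^*V_\beta$. So by the claim, the function
\[
a\mapsto\{(p,i)\mid p\Vdash\dot f(a)=i\}
\]
is constant on a set in $U$. Thus in $W[h]$, every function from $\theta_\beta$ to a smaller ordinal is constant on a set in $U$. It follows that $\theta_\beta$ is regular in $W[h]$, and that $U$ generates a $\theta_\beta$-complete nonprincipal ultrafilter there.
\end{proof}

\begin{lem}\label{collapse}
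If $(\alpha,\ell)\in J$, then every ordinal below $\theta_{\alpha+1}$ has cardinality at most $\lambda_\alpha$ in $W$.
\end{lem}
\begin{proof}
Write $g=g_{\alpha,\ell}$, so that $g\in W$. Let $x\in V_{\alpha+1}$. For each $n$, almost every $\sigma$ contains the constant function on $V_{\ell(n)}$ with value $x$. So (G2) gives $V_{\alpha+1}=\bigcup_{n<\omega}g(n)$.

Let $0<\nu<\theta_{\alpha+1}$, and let $\pi\in N$ map $V_{\alpha+1}$ onto $\nu$. Then $\nu=\bigcup_n\pi[g(n)]$. Since $g(n)\leq^*V_{\ell(n)}$, the order type of $\pi[g(n)]$ is less than $\theta_{\ell(n)}<\lambda_\alpha$. The increasing enumerations of these sets give a surjection in $W$ from a subset of $\omega\times\lambda_\alpha$ onto $\nu$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{final}]
By Lemma \ref{ZF}, $W$ and $W[h]$ satisfy $\ZF$. Let $\nu$ be an uncountable cardinal of $W[h]$. Since $\bR^N$ is countable there, $\nu\geq\theta_{\omega+1}$. Let $\beta$ be least such that $\nu\leq\theta_\beta$. If $\beta=\omega+1$, then $\nu=\theta_\beta$ is measurable by Lemma \ref{measure}.

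Suppose that $\beta=\alpha+1$ with $\alpha>\omega$, so that $\theta_\alpha<\nu\leq\theta_{\alpha+1}$. If $\alpha$ is a limit ordinal of countable cofinality in $N$, then $\nu=\theta_\beta$ by Lemma \ref{collapse}. Otherwise $\nu=\theta_\beta$ by Theorem \ref{GS}(4). In both cases $\nu$ is measurable by Lemma \ref{measure}.

Suppose that $\beta$ is a limit ordinal. By Theorem \ref{GS}(3), $\nu$ is $\theta_\beta$ or $\lambda_\beta$. If $\nu=\theta_\beta$, then $\beta$ has uncountable cofinality in $N$ by Lemma \ref{collapse}, so $\nu$ is measurable by Lemma \ref{measure}. If $\nu=\lambda_\beta$, then $\nu$ is a limit of measurable cardinals of $W[h]$, and it is singular by Corollary \ref{LS}(3).

In every case where $\nu=\theta_\beta$, the cardinals of $W[h]$ are bounded below $\nu$, by the same case analysis. So the uncountable successor cardinals of $W[h]$ are exactly the measurable cardinals $\theta_\beta$ found above. Its uncountable limit cardinals are exactly the singular cardinals $\lambda_\beta$.
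\end{proof}

This completes the proof of Theorem \ref{Main}.

\section{Final Remark}

Theorem \ref{complete} can be read as a strong compactness property of $N$ itself. For infinite $\alpha$ and $\beta$, the image of $\mu$ under $K_{\alpha,\beta+3}$ restricts to an ultrafilter in $N$. It is fine, it concentrates on subsets of $V_{\alpha+1}$ that are surjective images of $V_{\beta+3}$, and it is closed under intersections indexed by $V_\beta$. Its construction uses only the analysis of $\HOD$. It does not need a directed system analysis of $\HOD_s$ for $s\in\mathrm{Ord}^\omega$, which is listed as open in \cite{GS}.

Two questions remain. We have not shown that any form of countable choice holds in $W[h]$, and we do not know whether the conclusion of Theorem \ref{Main} is consistent with $\mathsf{DC}$. We also do not know its exact consistency strength. Theorem \ref{BS} gives a lower bound, and a Woodin limit of Woodin cardinals is now an upper bound.

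\end{document}
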